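\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\coker}{coker}
\newcommand{\mapin}{\mathrm{in}}
\newcommand{\mapout}{\mathrm{out}}

\title{Baum-Connes for all Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every Artin group satisfies the Baum-Connes conjecture with
coefficients. We deduce that Artin groups satisfy the Novikov and
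Kadison-Kaplansky conjectures, and that the $K$-theory of the reduced
$C^*$-algebra of an Artin group is the $K$-homology of its Salvetti complex.

The proof does not use rapid decay. It combines a procedure for shrinking the
support of an almost invariant Bott element with an action of the Artin group
on one half of a quantum group, and relies on a recent theorem of OpenAI
\cite{OAIpar} about complexes over zigzag algebras.
\end{abstract}

\section{Introduction}
\label{intro}
Let $(m_{ij})$ be a symmetric $n\times n$ matrix whose entries off the
diagonal lie in $\{2,3,\ldots,\infty\}$. The corresponding Artin group is
\[ A=\langle x_1,\ldots,x_n \mid
\underbrace{x_ix_jx_i\cdots}_{m_{ij}}=\underbrace{x_jx_ix_j\cdots}_{m_{ij}}
\quad\hbox{whenever}\ i\ne j\ \hbox{and}\ m_{ij}<\infty\rangle. \]
The normal closure of $x_1^2,\ldots,x_n^2$ is the {\em pure} Artin group $P$,
and $W=A/P$ is the Coxeter group. We say that $A$ has {\em spherical type} if
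$W$ is finite, that it has {\em large type} if no $m_{ij}$ equals $2$, and
that it is {\em right-angled} if all its relations are commutations.

Our main results are the following. They place no restriction on the matrix.

\begin{theorem}\label{main}
Every Artin group, and every subgroup of an Artin group, satisfies the
Baum-Connes conjecture with coefficients.
\end{theorem}

\begin{corollary}\label{maincor}
Let $A$ be any Artin group.
\begin{enumerate}
\item The Novikov conjecture holds for $A$.
\item The only idempotents in $C^*_r(A)$ are $0$ and $1$.
\item $K_*(C^*_r(A))$ is isomorphic to the $K$-homology of the Salvetti
complex of $A$, which is a finite complex.
\end{enumerate}
\end{corollary}

A countable group $G$ satisfies the Baum-Connes conjecture {\em with
coefficients} if the assembly map
\[ K^G_*(\underline{E}G;B)\longrightarrow K_*(B\rtimes_r G) \]
is bijective for every separable $G$-$C^*$-algebra $B$. The case $B=\C$ is the
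conjecture {\em without coefficients}; see \cite{Valette} for an introduction.
Counterexamples to that case, and to the Kadison-Kaplansky conjecture on
idempotents, have recently been announced \cite{OAIbc,OAIkk}, so some special
feature of the group has to be used.

The conjecture with coefficients was proved for pure braid groups by
Oyono-Oyono \cite{Oyono} and for braid groups by Schick \cite{Schick}. It
holds for right-angled Artin groups by the theorem of Higson and Kasparov
\cite{HK} on groups with the Haagerup property. Ciobanu, Holt and Rees
\cite{CHR} obtained the conjecture without coefficients for many groups of
large type, by proving rapid decay and applying Lafforgue's theorem
\cite{Lafforgue} to a CAT(0) action, and Haettel \cite{Haettel} supplied such
an action whenever all $m_{ij}\ge5$. Groups of large type are exact
\cite{BCGO}, so their assembly maps are injective. There is, however, an Artin
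group with no geometric CAT(0) action \cite{OAIcat}, and so the method of
\cite{CHR} cannot reach all Artin groups. Our route is different, and we do
not decide whether all Artin groups have rapid decay.

The feature that we use is the approximation of $P$ by torsion-free nilpotent
groups. A nilpotent quotient provides a Bott element that is almost invariant,
but whose support is far too large for it to be lifted to the original group.
We show that the size of the support can be halved repeatedly, with no loss of
invariance, until it falls below a bound that does not depend on the quotient.
Bott elements with estimates independent of dimension come from \cite{HK}, and
the use of open sets that meet orbits in bounded components is in the spirit
of \cite{GWY}.

Pure Artin groups were shown to be residually torsion-free nilpotent by Falk
and Randell \cite{FR} in the case of braid groups, and by Marin \cite{Marin}
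in spherical type. Like Marin, we obtain nilpotent quotients from a faithful
representation that depends on a parameter. Our operators are a folded form of
the braid symmetries of Park \cite{Park} and of Kashiwara, Kim, Oh and Park
\cite{KKOP}, who proved their action faithful in finite type \cite{KKOP2}. For
faithfulness in general we depend essentially on a result of the preprint
\cite{OAIpar}, stated below as Theorem~\ref{detect}. The solution of the
$K(\pi,1)$ conjecture \cite{OAIkpi} is used only for parts 2 and 3 of the
corollary.

Section~\ref{deduce} derives the main results from an analytic criterion and
the existence of a representation with two properties, U1 and U2. The
criterion is proved in Sections~\ref{reformulation} and~\ref{shrinking}.
Section~\ref{notation} fixes notation for quantum groups.
Section~\ref{graphs} constructs the representation and verifies U2 when all
$m_{ij}$ lie in $\{2,3,\infty\}$, and Section~\ref{arbitrary} passes to
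arbitrary Artin groups and verifies U1.

\section{Deducing Baum-Connes from a representation}
\label{deduce}
The analytic criterion is as follows.

\begin{theorem}\label{criterion}
Let $G$ be a finitely generated group with a normal subgroup $G_0$ of finite
index that is residually torsion-free nilpotent. Then $G$ satisfies the
Baum-Connes conjecture with coefficients.
\end{theorem}

Let $R\subset\Q(q)$ be the ring of rational functions with no pole at $q=-1$,
and put $h=q+1$. We consider two conditions on a linear action of $A$ on a free
$R$-module $U_R$, which may have infinite rank.
\begin{description}
\item[U1] The action is faithful.
\item[U2] Each vector of $U_R/hU_R$ is annihilated by some power of the
augmentation ideal of $\Q P$.
\end{description}

\begin{theorem}\label{representation}
Every Artin group has an action that satisfies U1 and U2.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
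We first show that any finitely generated subgroup $G_0$ of $P$ is residually
torsion-free nilpotent. Let $J$ be the augmentation ideal of $\Q G_0$. Each
power of $J$ has finite codimension and is finitely generated as a left ideal.
Hence the class of modules in which every vector is annihilated by a power of
$J$ is closed under extensions, and by U2 it contains $U_R/h^kU_R$ for all $k$.
On a cyclic submodule of $U_R/h^kU_R$ the group $G_0$ therefore acts by
unitriangular rational matrices. Since $\bigcap_k h^kU_R=0$, condition U1 shows
that these actions separate the elements of $G_0$.

The conjecture with coefficients passes to subgroups \cite{CE} and to
increasing unions \cite{BMP}. It holds for a group if it holds for a quotient
and for the preimages of all finite subgroups of that quotient \cite{Oyono}.
Now $W$ has the Haagerup property \cite{BJS}, so it satisfies the conjecture
\cite{HK}. If $G$ is a finitely generated subgroup of $A$ with finite image in
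$W$, then Theorem~\ref{criterion} applies with $G_0=G\cap P$. So the
conjecture holds for the preimage of each finite subgroup of $W$, and hence for
$A$ and its subgroups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Injectivity of the assembly map gives part 1. By \cite{OAIkpi} the Salvetti
complex is a finite classifying space for $A$. So $A$ is torsion-free, and
parts 2 and 3 are standard consequences of the conjecture \cite{Valette}.
\end{proof}

\section{Reformulation of the Baum-Connes conjecture}
\label{reformulation}
In this section and the next, $G$ and $G_0$ are as in Theorem~\ref{criterion},
and $F=G/G_0$. A separable $G$-$C^*$-algebra is {\em weakly contractible} if it
is $KK^{Q}$-equivalent to $0$ for every finite subgroup $Q$ of $G$. By the work
of Meyer and Nest \cite[Theorem 5.2]{MN}, the conjecture with coefficients
holds for $G$ provided that
\[ K_*(B\rtimes_rG)=0\quad\hbox{for every weakly contractible }B.\]
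Since we may suspend $B$, it is enough to treat $K_0$. So we fix a weakly
contractible $B$ and a class $\xi\in K_0(B\rtimes_rG)$, and aim to show that
$\xi=0$.

Let $\chi$ be the characteristic function of $(0,\infty)$. If two invertible
self-adjoint elements $H,H_0$ of a $C^*$-algebra agree modulo an ideal, we
write $\langle H,H_0\rangle$ for the class $[\chi(H)]-[\chi(H_0)]$ in the
$K_0$-group of that ideal. By approximating a projection, we can write
$\xi=\langle a,a_0\rangle$, where
\[ a=a_0+\sum_{s\in S}b_su_s,\qquad a_0\in M_r(\C),\quad b_s\in M_r(B),\quad
a^2\ge1,\quad a_0^2\ge1. \]
Here $S$ is a finite symmetric generating set of $G$, and the $u_s$ are the
unitaries that implement the action.

Let $Z$ be a second countable locally compact $G$-space, and $V$ a
finite-dimensional unitary $F$-module. Let $\Lambda$ be the exterior algebra of
$V$, with grading operator $\omega$, and let $c(v)$ be the sum of exterior
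multiplication by $v$ and its adjoint. So $c(v)$ anticommutes with $\omega$,
and $c(v)^2=|v|^2$. For $f:Z\to V$ we put
\[ \var(f)=\sup\{|f(sz)-sf(z)| : z\in Z,\ s\in S\}, \]
and similarly for scalar functions. We call a bounded continuous map $f$
{\em admissible} if $\var(f)\le\epsilon$ and $|f|\ge1/2$ outside a compact set,
where $\epsilon$ is about to be chosen. A {\em cutoff} for $f$ is a compactly
supported continuous function $\rho:Z\to[0,1]$ with $\var(\rho)\le2\epsilon$,
such that $\rho\ge1/4$ wherever $|f|<1/4$. The cutoffs form a convex set, which
contains $(1-2|f|)_+$. We define
\[ H=c(f)+\omega\rho a\rho,\qquad H_0=c(f)+\omega\rho a_0\rho \]
in $M_r(B^+\otimes C_b(Z)\otimes\End\Lambda)\rtimes_rG$, where $G$ acts
diagonally. Then
\[ H^2=|f|^2+\rho a\rho^2a\rho+\omega\rho\,(a\,c(f)-c(f)\,a)\,\rho. \]
The commutators of $a$ with $c(f)$ and with $\rho$ have norm at most
$2\epsilon\sum\|b_s\|$. So $H^2$ is within $C\epsilon$ of
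\[ |f|^2+\rho^2a^2\rho^2\ \ge\ |f|^2+\rho^4\ \ge\ 4^{-4}, \]
where $C$ depends only on the chosen expression for $a$. We now fix
$\epsilon\in(0,1)$ with $C\epsilon<4^{-4}$. {\em This choice does not depend on
$Z$ or $V$.} Both $H$ and $H_0$ are then invertible, and we obtain a class
\[ \xi(f)=\langle H,H_0\rangle\in
K_0\big((B\otimes C_0(Z)\otimes\End\Lambda)\rtimes_rG\big). \]
It is independent of the cutoff, and is compatible with restriction to closed
invariant subsets. In particular, it is unchanged by an admissible homotopy,
that is, by an admissible map on $Z\times[0,1]$. If $Z$ is a point and $V=0$,
then $\xi(f)=\xi$.

By a {\em Bott map} of a unitary $F$-module $V'$ we mean a continuous
equivariant map $V'\to V'$ that is the identity on the unit ball and has norm
$1$ outside it. An example is the radial retraction $\pi(v)=v/\max(1,|v|)$,
which is $1$-Lipschitz.

\begin{lemma}\label{thom}
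Let $f$ be admissible and let $\beta$ be a Bott map of $V'$. Then the map
$f\oplus\beta:Z\times V'\to V\oplus V'$ satisfies $\xi(f\oplus\beta)=0$ if and
only if $\xi(f)=0$.
\end{lemma}
\begin{proof}
Take $\rho=(1-2|f|)_+$, and use the cutoff $\rho(z)(1-2|v|)_+$ for
$f\oplus\beta$. With primes referring to $V'$, the resulting element has the
form
\[ \big(r_1c(f)+r_2\,\omega\rho a\rho\big)\otimes\omega'+1\otimes c(\beta), \]
where $r_1,r_2$ are bounded continuous functions of $|v|$ that equal $1$ at
$0$, and $r_2$ vanishes at infinity. The two summands anticommute, so every
element of this form is invertible. Hence we may deform $r_1$ and $r_2$ to
$1/\max(1,|v|)$, and $\beta$ to $\pi$. Up to a positive function, the element
is now $H\otimes\omega'+1\otimes c(v)$. After deforming $H$ to $2\chi(H)-1$,
its positive spectral projection is
\[ \chi(H)\otimes e_++(1-\chi(H))\otimes e_-,\qquad
e_\pm=\chi(\pm\omega'+c(v)). \]
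We treat $H_0$ in the same way. So $\xi(f\oplus\beta)$ is the product of
$\xi(f)$ with $[e_+]-[e_-]$, the equivariant Bott class of $V'$. That class is
invertible in $KK^F$ \cite{Kasparov}, and hence in $KK^G$.
\end{proof}

Let $Z_f=\{z:|f(z)|<1/2\}$. For $z\in Z_f$, let $\Omega(z)$ be the connected
component of $1$ in the set $\{g\in G:gz\in Z_f\}$, where $g$ is regarded as
adjacent to $sg$ for $s\in S$.

\begin{lemma}\label{vanish}
If $f$ is admissible and the sets $\Omega(z)$ have bounded size, then
$\xi(f)=0$.
\end{lemma}
\begin{proof}
Put $B'=B\otimes\End\Lambda$. The sets $Y_g=\{z\in Z_f:g\in\Omega(z)\}$ are
open, and all but finitely many are empty. Since $\Omega(gz)=\Omega(z)g^{-1}$
for $g\in\Omega(z)$, the finite sum
\[ D=\sum_g u_g\,C_0(Y_g,B') \]
is a $C^*$-algebra. With the cutoff $(1-2|f|)_+$ we have $H-H_0\in M_r(D)$, and
$H_0$ multiplies $M_r(D)$ into itself. So $\xi(f)$ comes from $K_0(D)$.

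The open sets $\{z:|\Omega(z)|\ge j\}$ define a finite chain of ideals $D_j$ in
$D$. The set where $|\Omega(z)|=j$ is the disjoint union of finitely many
relatively open sets $Z_\Omega=\{z:\Omega(z)=\Omega\}$, and
$gZ_\Omega=Z_{\Omega g^{-1}}$ for $g\in\Omega$. So $D_j/D_{j+1}$ is a finite
direct sum of matrix algebras over algebras $C_0(Z_\Omega,B')\rtimes Q_\Omega$,
where $Q_\Omega$ is the finite group $\{g:\Omega g=\Omega\}$. These have zero
$K$-theory, because $B$ is weakly contractible. Hence $K_*(D)=0$.
\end{proof}

\section{Shrinking a Bott element}
\label{shrinking}
Let $G_n$ be the kernel of the map from $G_0$ onto its largest torsion-free
nilpotent quotient of class at most $n$. These subgroups are normal in $G$,
and decrease to the trivial group. We put $\Gamma_n=G/G_n$ and $N_n=G_0/G_n$,
and drop the subscript when $n$ is fixed.

We define a {\em model over $\Gamma$} to be a proper $\Gamma$-space $Z$,
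together with a continuous map $f$ from $Z$ to the closed unit ball of a
finite-dimensional unitary $F$-module, such that
\begin{enumerate}
\item[(i)] $\var(f)<\epsilon$;
\item[(ii)] the function $\delta_f=1-|f|^2$ has compact support;
\item[(iii)] if $\xi(f)=0$ then $\xi=0$.
\end{enumerate}
Note that $N$ acts freely on $Z$, so stabilisers in $\Gamma$ have order at most
$|F|$. Put $\kappa=\epsilon/24$, and fix $p\ge1$ with
$|S|(1-\kappa)^{2p}\le1/2$. The {\em mass} of a model is the finite number
\[ m(f)=\sup_{z\in Z}\ \sum_{\gamma\in\Gamma}\delta_f(\gamma z)^p. \]

\begin{proposition}\label{bounded}
There is a constant $M$ such that, for every $n$, there is a model over
$\Gamma_n$ of mass at most $M$.
\end{proposition}

We need three lemmas. The first provides a model with no control on its mass.

\begin{lemma}\label{start}
There is a model over each $\Gamma_n$.
\end{lemma}
\begin{proof}
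Let $\mathbf N$ be the complex Malcev completion of $N$, and $V$ its Lie
algebra. Then $\Gamma$ is a discrete subgroup of an extension $\Gamma'$ of
$\mathbf N$ by $F$. A finite group has no higher cohomology with coefficients
in a complex vector space. So, by induction on the class, we have
$\Gamma'=\mathbf N\rtimes F$, and every finite subgroup of $\Gamma'$ is
conjugate into $F$. The group $\Gamma'$ acts properly on
$\Gamma'/F\cong\mathbf N\cong V$, with $F$ acting linearly.

Choose an $F$-invariant inner product on $V$. Let $V_i$ be the orthogonal
complement of the $(i+1)$-st term of the lower central series in the $i$-th,
and let $d_t$ act on $V_i$ as multiplication by $t^i$. For $t>0$ we define an
action of $\Gamma'$ by $\alpha_t(g)=d_tgd_t^{-1}$. If $g=(\exp X,\phi)$, then
$\alpha_t(g)v$ is the Campbell-Hausdorff product of $d_tX$ and $\phi v$ for the
bracket $d_t[d_t^{-1}\cdot,d_t^{-1}\cdot]$, and this bracket is polynomial in
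$t$. So the family extends continuously to $t=0$, with $\alpha_0(g)=\phi$.

Let $\beta$ be the Bott map with $\beta(d_Tv)=v$ for $|v|=1$ and $T\ge1$. We
have $\alpha_t(g)d_T=d_T\alpha_{t/T}(g)$, and the maps $\beta\circ d_T$ with
$T\ge1$ are equicontinuous near the unit sphere. It follows that the variation
of $\beta:(V,\alpha_t)\to(V,\alpha_0)$ tends to $0$ with $t$. Choose
$\lambda>0$ such that it is less than $\epsilon$ for $t\le\lambda$. Then
$\beta$ defines an admissible map on the $\Gamma$-space $V\times[0,\lambda]$.

On this space $F$ acts by a product action. So evaluation of
$C_0(V\times[0,\lambda])$ at either end is an equivariant homotopy equivalence
for every finite subgroup of $\Gamma$. Since $\Gamma$ is amenable, such a map
is a $KK^\Gamma$-equivalence, by \cite{HK} and \cite[Theorem 8.5]{MN}. Hence it
is a $KK^G$-equivalence. So $\xi(\beta)$ vanishes at $t=\lambda$ if and only if
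it vanishes at $t=0$, and by Lemma~\ref{thom} this happens only if $\xi=0$.
Thus $(V,\alpha_\lambda)$ and $\beta$ form a model.
\end{proof}

The second lemma says that the groups $\Gamma_n$ contain no expanders, in a
sense that is uniform in $n$. We write $|\mu|$ for the sum of the values of a
non-negative function $\mu$.

\begin{lemma}\label{noexpanders}
Given $K\ge1$ and $\eta>0$, there is a constant $D>0$ with the following
property. Let $n$ be arbitrary, let $O$ be a transitive $\Gamma_n$-set on which
$N_n$ acts freely, and let $\mu:O\to[0,1]$ be summable, with
$\mu(sy)\le K\mu(y)$ for $s\in S$, $y\in O$. Then there is a finitely supported
map $\phi:O\to\C^k$, for some $k$, such that $|\phi(sy)-\phi(y)|<\kappa$ for
$s\in S$, $y\in O$, and
\[ \sum_{y,y'\in O}\mu(y)\mu(y')\,e^{-|\phi(y)-\phi(y')|^2}
<\eta|\mu|^2+D. \]
\end{lemma}
\begin{proof}
Suppose that $(O_j,\mu_j)$ is a counterexample for $D=j$. Taking $\phi=0$ shows
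that $|\mu_j|\to\infty$, so the largest atom of $\mu_j/|\mu_j|$ tends to $0$.
Let $X$ be the ultraproduct of these probability spaces along a non-principal
ultrafilter, with its Loeb measure; all limits in $j$ are taken along the
ultrafilter. Recall that every measurable subset of $X$ agrees almost
everywhere with an ultraproduct of subsets, which can be taken to be finite.
The group $G$ acts on $X$, and $g$ distorts measure by a factor of at most
$K^{|g|}$.

We claim that the $\sigma$-algebra of $G$-invariant sets has no atoms. Granting
this, divide $X$ into $k$ invariant sets of measure $1/k$, and represent them
by disjoint finite sets $X^1_j,\ldots,X^k_j\subset O_j$. Let the $i$-th
coordinate of $\phi_j(y)$ be the minimum of $k$ and
$\frac\kappa2\,d(y,O_j\setminus X^i_j)$, where $d$ is distance in the Schreier
graph. Then $|\phi_j(sy)-\phi_j(y)|<\kappa$. By invariance, the probability
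that $\phi_j$ equals $k$ times the $i$-th basis vector tends to $1/k$. So the
sum in the lemma, divided by $|\mu_j|^2$, has limit at most $1/k+e^{-2k^2}$.
For large $k$ this is a contradiction.

Suppose that the claim fails. Since $F$ is finite, the $G_0$-invariant sets
then have an atom $Y$. Each $O_j$ is a union of at most $|F|$ orbits of $G_0$,
and $Y$ lies in an ultraproduct of such orbits. We identify the $j$-th of them
with the nilpotent group that acts freely on it, and call that group $N^j$. The
normalised restriction $\nu$ of the measure to $Y$ is then an ultraproduct of
probability measures $\nu_j$ on $N^j$, whose largest atoms tend to $0$.

It is enough to find functions $h_1,h_2,\ldots$ on $Y$, bounded by $1$ and with
variance bounded away from $0$, such that
\begin{equation}\label{almostinv}
\|h_r\circ g-h_r\|_{L^1(\nu)}\to0\quad\hbox{for every }g\in G_0.
\end{equation}
For a diagonal choice of representatives then gives an invariant function with
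positive variance, whereas $Y$ is an atom.

Choose a central series $N^j=N^j_0>N^j_1>\cdots>1$ with infinite cyclic
factors. A {\em level} is a sequence $l=(l_j)$ of indices in these series;
levels are totally ordered by the ultrafilter. A {\em cell} of level $l$ is an
ultraproduct of cosets of the groups $N^j_{l_j}$. Let $b(l)$ be the largest
measure of a cell of level $l$, and call $l$ {\em coarse} if $b(l)>0$. The
first level is coarse and the last is not. Since $G_0$ permutes the cells of
each level, the cells of positive measure at a coarse level cover almost all of
$Y$. There are two cases.

Suppose first that $l$ is coarse and $l+1$ is not. Let $C_1,C_2,\ldots$ be the
cells of level $l$ with positive measure. Using coset representatives, extend
the map $N^j_{l_j}\to N^j_{l_j}/N^j_{l_j+1}\cong\Z$ to a function
$t_j:N^j\to\Z$ for which $t_j(gy)-t_j(y)$ depends only on $g$ and on the coset
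$yN^j_{l_j}$. The fibres of $t_j$ meet these cosets in cosets of $N^j_{l_j+1}$,
so $\max_k\nu_j(t_j^{-1}(k))\to0$. Hence
\[ \int_0^1\Big|\int e^{2\pi i\zeta t_j}\,d\nu_j\Big|^2d\zeta
=\sum_k\nu_j(t_j^{-1}(k))^2\longrightarrow0. \]
Fix $r$. As $g$ runs over the first $r$ elements of an enumeration of $G_0$,
and $y$ over the cosets that represent $C_1,\ldots,C_r$, the difference
$t_j(gy)-t_j(y)$ takes at most $r^2$ values. By the pigeonhole principle, the
set of $\zeta\in\R/\Z$ that multiply all these values to within $1/r$ of an
integer has measure at least $r^{-r^2}$. So we can choose $\zeta_j$ in this set
such that $h_r=\lim_je^{2\pi i\zeta_jt_j}$ has mean $0$. These functions have
variance $1$ and satisfy (\ref{almostinv}).

Suppose instead that $l+1$ is coarse whenever $l$ is. Then $b$ takes
arbitrarily small positive values. Indeed, for $0<\tau<1$, let $l_j$ be the
last index at which some coset has measure at least $\tau$; then $l$ is coarse,
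and so $0<b(l+1)\le\tau$. Choose coarse levels $l^1<l^2<\cdots$ with
$b(l^r)\to0$, and let $C_r(y)$ be the cell of level $l^r$ that contains $y$.
The lexicographic orders on the groups $N^j$ give $G_0$-invariant total orders
on the cells of each level, compatible with inclusion. Write $y'<y$ if
$C_r(y')<C_r(y)$ for some $r$, and put
\[ h_r(y)=\frac{\nu\{y'\in C_r(y):y'<y\}}{\nu(C_r(y))}. \]
Since the measures of the cells tend to $0$, each $h_r$ is uniformly
distributed on $[0,1]$. For $g\in G_0$, let $J$ be the density of
$E\mapsto\nu(gE)$ on the $\sigma$-algebra generated by the cells of positive
measure of all the levels $l^r$, and let $J_r(y)$ be its mean over $C_r(y)$.
The number $h_r(gy)$ is given by the formula for $h_r(y)$ with $J\nu$ in place
of $\nu$. As $J\ge K^{-|g|}$, we get
\[ \|h_r\circ g-h_r\|_1\le K^{|g|}\,\|J-J_r\|_1, \]
and this tends to $0$ by martingale convergence. So (\ref{almostinv}) holds
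again.
\end{proof}

\begin{lemma}\label{halve}
There is a constant $M$, independent of $n$, such that if there is a model over
$\Gamma_n$ of mass $m>M$, then there is one of mass at most $m/2$.
\end{lemma}
\begin{proof}
Define $\eta$ by $5|F|^2\eta=e^{-4}4^{-p-1}$, let $D$ be given by
Lemma~\ref{noexpanders} with $K=(1-\kappa)^{-2p}$, and put $M=\sqrt{D/\eta}$.
Let $(Z,f)$ be a model of mass $m>M$. We define
\[ w(z)=\max_{\gamma\in\Gamma}\,(1-\kappa)^{|\gamma|}\,
\delta_f(\gamma z)^{1/2},\qquad \mu=w^{2p}. \]
Then $w\in C_0(Z)$, $\delta_f\le w^2\le1$, and $w(sz)\ge(1-\kappa)w(z)$ for
$s\in S$. Bounding the maximum that defines $\mu$ by a sum, and using the
choice of $p$, we see that $\sum_\gamma\mu(\gamma z)$ converges locally
uniformly and is at most $2m$.

We first construct a bounded continuous map $\phi:Z\to\C^k$, where $G$ acts
trivially on $\C^k$, such that $\var(\phi)\le\kappa$ and
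\begin{equation}\label{slab}
\sum_{\gamma\,:\,|\phi(\gamma z)-t|<1}\mu(\gamma z)\le2^{-p-1}m
\qquad\hbox{for all }z\in Z,\ t\in\C^k.
\end{equation}
For this it suffices that the quantity
\[ \E_z(\phi)=\sum_{\gamma,\gamma'}\mu(\gamma z)\mu(\gamma'z)\,
e^{-|\phi(\gamma z)-\phi(\gamma'z)|^2} \]
is less than $e^{-4}(2^{-p-1}m)^2=5|F|^2\eta m^2$ for all $z$. Given $z$, apply
Lemma~\ref{noexpanders} to the orbit $\Gamma z$, and extend the resulting map
to a compactly supported continuous map $\phi_z$ on $Z$. Then
\[ \E_z(\phi_z)<|F|^2(4\eta m^2+D)<5|F|^2\eta m^2. \]
By continuity and properness, this inequality and the inequalities
$|\phi_z(sy)-\phi_z(y)|<\kappa$ remain true on an invariant open neighbourhood
of $\Gamma z$. Finitely many of these neighbourhoods, with maps $\phi_i$, cover
the set $\Gamma\cdot\mathrm{supp}\,\delta_f$, outside which $\mu=0$. Choose
invariant continuous functions $\psi_i\ge0$ supported in them, with
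$\sum\psi_i^2\le1$ and with equality on that set. Let
$\phi=\bigoplus_i\psi_i\phi_i$. Then $\var(\phi)\le\kappa$, and convexity of
the exponential gives $\E_z(\phi)\le\sum_i\psi_i(z)^2\E_z(\phi_i)$. This proves
(\ref{slab}).

Now we define a map on $Z\times\C^k$ by
\[ f_1(z,t)=\Big(\big(1-\tfrac14w(z)^2\big)f(z),\ \
2w(z)\,\pi(t-\phi(z))\Big). \]
The factor in the first component is there to pay for the variation of the
second. Let $\epsilon'=\max(\var(f),\epsilon/2)$, so that $\epsilon'<\epsilon$
and $\kappa\le\epsilon'/12$. In estimating $f_1(sz,t)-sf_1(z,t)$ we may assume,
since $S$ is symmetric, that $w=w(z)\ge w(sz)$. Then $w-w(sz)\le\kappa w$. So
the first component of the difference has norm at most
\[ (1-\tfrac14w^2)\epsilon'+\tfrac12\kappa w^2\le(1-\tfrac18w^2)\epsilon', \]
and the second has norm at most $4\kappa w\le\epsilon'w/3$. Hence
$\var(f_1)\le\epsilon'$. Also
\[ |f_1|^2\ge(1-\tfrac12w^2)(1-w^2)+4w^2|\pi(t-\phi)|^2. \]
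So $|f_1|^2\ge1-2w^2$ everywhere, and $|f_1|\ge1$ where $|t-\phi|\ge1$.

Choose $\tau>1$ with $\tau\epsilon'<\epsilon$, and put $f_2=\pi(\tau f_1)$.
Then $\var(f_2)<\epsilon$ and $\delta_{f_2}\le2w^2$. Moreover $\delta_{f_2}$
vanishes unless $|t-\phi|<1$ and $2w^2>1-\tau^{-2}$, so it has compact support.
By (\ref{slab}) we have $m(f_2)\le2^p\cdot2^{-p-1}m=m/2$.

It remains to check (iii). The linear homotopy from $f\oplus\pi$ to $f_1$ has
variation at most $\epsilon$. Where $w\le1/2$, its first component has norm at
least $\frac{15}{16}\cdot\frac{\sqrt3}2>\frac12$. The set where $w\ge1/2$ is
compact, and over it the second component has norm at least $1/2$ once $|t|$ is
large, since $\pi(t)$ and $\pi(t-\phi)$ are then nearby unit vectors. So this
homotopy is admissible. So is the linear homotopy from $f_1$ to its positive
multiple $f_2$. Hence $\xi(f_2)=\xi(f\oplus\pi)$, and (iii) follows from
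Lemma~\ref{thom}.
\end{proof}

Proposition~\ref{bounded} follows from Lemma~\ref{start} and finitely many
applications of Lemma~\ref{halve}.

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $L$ be an integer greater than $(4/3)^pM$. Choose $n$ so that
$G\to\Gamma_n$ is injective on the ball of radius $L$, and take a model $(Z,f)$
over $\Gamma_n$ of mass at most $M$. Since $\delta_f>3/4$ on $Z_f$, for each
$z$ there are fewer than $L$ elements $\gamma\in\Gamma_n$ with
$\gamma z\in Z_f$. If $\Omega(z)$ had at least $L$ elements then, being
connected and containing $1$, it would have at least $L$ elements in the ball
of radius $L$, and these would have distinct images in $\Gamma_n$. So
$|\Omega(z)|<L$ for all $z\in Z_f$. By Lemma~\ref{vanish} we have $\xi(f)=0$,
and hence $\xi=0$.
\end{proof}

\section{Notation for quantum groups}
\label{notation}
The rest of the paper proves Theorem~\ref{representation}, and is independent
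of Sections~\ref{reformulation} and~\ref{shrinking}.

Let $\Theta$ be a finite graph without loops, with $c_{ij}$ edges between the
vertices $i$ and $j$. We give the lattice with basis $(\alpha_i)$ the symmetric
form with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-c_{ij}$. Let $U$ be
the negative half of the corresponding quantum group over $\Q(q)$. It has
generators $f_i$, to which we give degree $\alpha_i$, and an anti-automorphism
$*$ that fixes them. For $u$ of degree $\nu$, and $j\ne i$, we put
\[ \ad_i(u)=uf_i-q^{-(\alpha_i,\nu)}f_iu,\qquad
f_{ij,m}=\ad_i^m(f_j)/[m]!, \]
where $[m]=(q^m-q^{-m})/(q-q^{-1})$. The Serre relations say that $f_{ij,m}=0$
for $m>c_{ij}$. Let $T_i$ be Lusztig's automorphism $T''_{i,1}$ of the whole
quantum group. The $T_i$ satisfy the braid relations, so $T_w$ is defined for
$w$ in the Weyl group. Put $U_i=U\cap T_i(U)$. We use three known facts.

\begin{description}
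\item[Q1] \cite[Sections 37.2, 38.1]{Lusztig} The algebra $U_i$ is generated by
the $f_{ij,m}$, and
\[ U=\bigoplus_{n\ge0}f_i^nU_i=\bigoplus_{n\ge0}U_i^*f_i^n. \]
The map $T_i^{-1}$ restricts to an isomorphism $U_i\to U_i^*$, which sends
$f_{ij,m}$ to $f^*_{ij,c_{ij}-m}$.

\item[Q2] \cite{Kimura,Tanisaki} Let $w=s_{i_1}\cdots s_{i_l}$ be a reduced
word. Then $U\cap T_w(U)\subseteq T_{w'}(U)$ for every prefix $w'$ of $w$, and
$U$ is spanned by the elements
\[ f_{i_1}^{a_1}\,T_{i_1}(f_{i_2})^{a_2}\cdots
T_{i_1}\!\cdots T_{i_{l-1}}(f_{i_l})^{a_l}\,u,\qquad u\in U\cap T_w(U). \]

\item[Q3] \cite{Kashiwara,Kashiwara2,Saito} Let $\LL$ be the crystal lattice of
$U$ at $q=0$, and $B(\infty)\subset\LL/q\LL$ the crystal basis. Both are stable
under $*$. We have $\LL=\bigoplus_nf_i^{(n)}(\LL\cap U_i)$, where
$f_i^{(n)}=f_i^n/[n]!$. Each $b\in B(\infty)$ is represented by $f_i^{(n)}u$,
where $n=\varepsilon_i(b)$ and $u\in\LL\cap U_i$ represents $\tilde e_i^nb$.
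The map $T_i^{-1}$ takes $\LL\cap U_i$ onto $\LL\cap U_i^*$, and induces a
bijection
\[ \mathsf S_i:\{b:\varepsilon_i(b)=0\}\to\{b:\varepsilon_i^*(b)=0\}, \]
the Saito reflection.
\end{description}

\section{Artin groups of graphs}
\label{graphs}
Let $A(\Theta)$ be the Artin group with a generator $x_i$ for each vertex of
$\Theta$, in which $m_{ij}$ is $2$, $3$ or $\infty$ according as $c_{ij}$ is
$0$, $1$ or larger.

\subsection{The action on the quantum group}
By Q1, there is a linear automorphism $\theta_i$ of $U$ defined by
\[ \theta_i(f_i^nu)=T_i^{-1}(u)\,f_i^n\qquad(u\in U_i,\ n\ge0). \]

\begin{proposition}\label{action}
The rule $x_i\mapsto\theta_i$ defines an action of $A(\Theta)$ on $U$. It
preserves $\LL$, and permutes $B(\infty)$ according to the formula
\[ \theta_i(b)=(\tilde f_i^*)^n\,\mathsf S_i(\tilde e_i^nb),\qquad
n=\varepsilon_i(b). \]
\end{proposition}
\begin{proof}
The statements about $\LL$ and $B(\infty)$ follow from Q3 and its image under
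$*$. To check the relations, suppose that $c_{ij}=1$, and let $w=s_is_js_i$.
Then $T_i(f_j)=T_j^{-1}(f_i)=f_jf_i-qf_if_j$, and likewise with $i,j$
exchanged. Take $y=f_i^aT_i(f_j)^bf_j^c$ and $u\in U\cap T_w(U)$. Since $U_i$
and $U_j$ are subalgebras, Q2 gives
\begin{align*}
\theta_i(yu)&=f_j^b\,T_j(f_i)^c\,T_i^{-1}(u)\,f_i^a,\\
\theta_j\theta_i(yu)&=f_i^c\,T_j^{-1}T_i^{-1}(u)\,T_i(f_j)^a\,f_j^b,\\
\theta_i\theta_j\theta_i(yu)&=T_w^{-1}(u)\,f_j^a\,T_j(f_i)^b\,f_i^c.
\end{align*}
The monomials $y$ span the subalgebra generated by $f_i$ and $f_j$. So for
every $y$ in that subalgebra we have
$\theta_i\theta_j\theta_i(yu)=T_w^{-1}(u)\,\iota(y)$, where $\iota$ is the
automorphism that exchanges its two generators. This formula is symmetric in
$i$ and $j$, and the products $yu$ span $U$. Hence
$\theta_i\theta_j\theta_i=\theta_j\theta_i\theta_j$. If $c_{ij}=0$ and
$w=s_is_j$, then in the same way both $\theta_i\theta_j$ and $\theta_j\theta_i$
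send $f_i^af_j^bu$ to $T_w^{-1}(u)f_i^af_j^b$.
\end{proof}

\subsection{Verifying U2 for Artin groups of graphs}
Let $U_R$ be the $R$-subalgebra of $U$ generated by the $f_j$. Its homogeneous
components are finitely generated and torsion-free over the principal ideal
domain $R$, so $U_R$ is free.

\begin{proposition}\label{unipotent}
The action of $A(\Theta)$ preserves $U_R$ and satisfies U2.
\end{proposition}
\begin{proof}
The elements $[m]$ with $m\ge1$ are units of $R$, so the $R$-algebra $U_{i,R}$
generated by the $f_{ij,m}$ lies in $U_R$. It is stable under $\ad_i$, which is
a twisted derivation. Hence $\sum_nf_i^nU_{i,R}$ is closed under right
multiplication by all the generators, and so
\[ U_R=\bigoplus_nf_i^nU_{i,R}=\bigoplus_nU_{i,R}^*f_i^n. \]
By Q1 it follows that $\theta_i(U_R)=U_R$. It also follows that the reductions
of $U_{i,R}$ and $U_{i,R}^*$ modulo $h$ embed in $\bar U=U_R/hU_R$.

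From now on we work in $\bar U$, where $q=-1$. For $u,u'$ of degrees $\nu,\nu'$
we put
\[ [u,u']=uu'-(-1)^{(\nu,\nu')}u'u. \]
This bracket is antisymmetric and satisfies the Jacobi identity, up to the
corresponding signs, and $\ad_i(u)=[u,f_i]$. With $c=c_{ij}$, induction on $m$
gives $f_{ij,m}^*=(-1)^{(c+1)m}f_{ij,m}$. So $U_{i,R}$ and $U_{i,R}^*$ have the
same image in $\bar U$, and $T_i^{-1}$ induces an automorphism $\tau_i$ of that
image, with
\[ \tau_i(f_{ij,m})=(-1)^{(c+1)(c-m)}f_{ij,c-m}. \]
Since $c(c+1)$ is even, $\tau_i^2=1$. Since $\tau_i$ acts on degrees by the
reflection $s_i$, it preserves brackets.

Let $L$ be the smallest subspace that contains all the $f_j$ and is closed
under brackets, and define $L_i$ in the same way from the $f_{ij,m}$. Then
$\tau_i(L_i)=L_i$ and $[L_i,f_i]\subseteq L_i$, so $L=\Q f_i+L_i$. Let $F_d$ be
the span of the products of at most $d$ homogeneous elements of $L$, with
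$F_{-1}=0$. Modulo $F_{d-1}$ the factors of such a product commute up to sign.
So $F_d$ is spanned by the elements $f_i^nu$, where $u$ is a product of at most
$d-n$ homogeneous elements of $L_i$. If $u$ has degree $\nu$, then
\[ \theta_i(f_i^nu)=\tau_i(u)f_i^n\equiv(-1)^{n(\alpha_i,\nu)}f_i^n\tau_i(u)
\pmod{F_{d-1}}. \]
As $(\alpha_i,s_i\nu)=-(\alpha_i,\nu)$, we see that $\theta_i$ preserves each
$F_d$ and that $\theta_i^2$ is the identity on $F_d/F_{d-1}$. So the filtration
is invariant under $A(\Theta)$, and the pure Artin group acts trivially on its
factors. Hence $F_d$ is annihilated by the $(d+1)$-st power of the augmentation
ideal. The union of the $F_d$ is $\bar U$.
\end{proof}

\section{Arbitrary Artin groups}
\label{arbitrary}
We shall map a given Artin group to some $A(\Theta)$, and show that it acts
faithfully on $B(\infty)$ by comparing this action with an action on complexes.

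\subsection{Complexes over zigzag algebras}
The zigzag algebra of $\Theta$ over $\C$ \cite{HuKh} has an indecomposable
graded projective module $P_v$ for each vertex $v$. The maps between these have
a basis consisting of the identities, a map $p_a:P_v\to P_{v'}$ for each
oriented edge $a$ from $v$ to $v'$, and a map $t_v:P_v\to P_v$ for each $v$.
These have {\em length} $0$, $1$ and $2$ respectively, and length is the
grading. If $\bar a$ is the reverse of $a$, then $p_{\bar a}p_a=t_v$. All other
products of basis elements of positive length are zero.

We consider bounded complexes $X$ of finitely generated graded projective
modules, and $\Hom$ includes maps of all degrees. The {\em twist}
\[ \Phi_v(X)=\mathrm{Cone}\big(P_v\otimes\Hom(P_v,X)\to X\big) \]
is an autoequivalence of their homotopy category. For a set of pairwise
non-adjacent vertices, the composite of the twists is the cone on the sum of
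the evaluation maps. See \cite{HuKh} and \cite[Section 2]{OAIpar}.

\begin{theorem}[\cite{OAIpar}]\label{detect}
For every Artin group $A$ there is a finite graph $\Theta$ without loops, with
disjoint sets of vertices $I_0,I_1,\ldots,I_n$, such that:
\begin{enumerate}
\item[(1)] no edge has both ends in the same $I_i$, and if $1\le i<j\le n$ and
$m_{ij}<\infty$, then $I_i\cup I_j$ spans a disjoint union of paths with
$m_{ij}-1$ vertices each;
\item[(2)] when $x_i$ acts as $\prod_{v\in I_i}\Phi_v$, any word in the
$x_i^{\pm1}$ that fixes each $P_v$ with $v\in I_0$, up to graded homotopy
equivalence, represents the identity of $A$.
\end{enumerate}
\end{theorem}

In the notation of \cite[Sections 1.2 and 2]{OAIpar}, part (2) is the equality
$H(S,1)=A_X$ with $X=\emptyset$. The graph is the unfolded graph constructed
there, following Heng and Licata \cite{HL}; the set $I_0$ lies over the framing
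vertex $f$, and (1) is read off from the fusion rules. The algebra used there
takes the form above when we choose bases of opposite arrow spaces that are
dual under its symmetric trace, and scale each $t_v$ to have trace $1$.

We may assume that $\Theta$ is bipartite. For let $\Theta'$ be its bipartite
double cover, with vertices $(v,\pm)$. The functor that sends $P_{(v,\pm)}$ to
$P_v$, and each basis map to its image, carries $\Phi_{(v,+)}\Phi_{(v,-)}$ to
$\Phi_v$. So the theorem holds for $\Theta'$ and the preimages of the $I_i$.

Since $\Theta$ is now bipartite, a module over its preprojective algebra is a
family of spaces $V_v$ and maps $y_a:V_v\to V_{v'}$ such that
\begin{equation}\label{preproj}
\sum_{a\ \mathrm{leaving}\ v}y_{\bar a}\,y_a=0\qquad\hbox{for each }v.
\end{equation}
Let $S_v$ be the one-dimensional module at $v$. Let $\tilde V_v$ be the sum of
the spaces $V_{v'}$ over the edges leaving $v$, with the evident maps
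$\mapout:V_v\to\tilde V_v$ and $\mapin:\tilde V_v\to V_v$. The reflection
$\Sigma_vM$ of a module $M$ \cite{BK} is obtained by replacing $V_v$ by
$\ker(\mapin)$, the map $\mapout$ by the inclusion, and the map $\mapin$ by
$\mapout\circ\mapin$.

Every complex is homotopy equivalent to a minimal one, which is unique up to
isomorphism and has the form
\[ X=\bigoplus_vP_v\otimes V_v,\qquad
d=\sum_ap_a\otimes y_a+\sum_vt_v\otimes z_v, \]
with bigraded spaces $V_v$. The equation $d^2=0$ is exactly (\ref{preproj}). So
the $V_v$ and $y_a$, with their gradings forgotten, form a nilpotent module
$M(X)$. The next two lemmas are close in spirit to the layer calculus and the
rigidity statements of \cite{OAIkpi,OAIpar}.

\begin{lemma}\label{twistlem}
There is an exact sequence
\[ 0\to S_v^{\,k}\to M(\Phi_vX)\to\Sigma_vM(X)\to0, \]
where $k$ is the dimension of the cokernel of $\mapin:\tilde V_v\to V_v$ in
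$M(X)$. For $v'\ne v$, the twist does not change the bigraded space $V_{v'}$.
\end{lemma}
\begin{proof}
Sorting maps by length gives $\Hom(P_v,X)=V_v\oplus\tilde V_v\oplus t_vV_v$.
The differential is $(\mapout,z_v)$ on the first summand, $\mapin$ on the
second, and zero on the third. After tensoring with $P_v$, evaluation maps the
first summand identically onto $P_v\otimes V_v\subseteq X$, maps the second by
the $p_a$, and maps the third by $t_v$.

In the cone, we cancel that identity map by Gaussian elimination. Apart from
terms of length $2$, this creates maps of length $1$ from the neighbours of $v$
to $P_v\otimes(\tilde V_v\oplus t_vV_v)$, given by
$(\mapout\circ\mapin,\ z_v\circ\mapin)$. Next we cancel a complement of
$\ker(\mapin)$ in $\tilde V_v$ against its image in $t_vV_v$. This alters only
terms of length $2$, and leaves a minimal complex. Its space at $v$ is
$\ker(\mapin)\oplus\coker(\mapin)$. The outgoing map is the inclusion on the
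first summand and zero on the second, and the first component of the incoming
map is $\mapout\circ\mapin$. So the second summand is a submodule, with
quotient $\Sigma_vM(X)$.
\end{proof}

\begin{lemma}\label{rigid}
Suppose that $X$ is obtained from some $P_v$ by twists and their inverses. Then
the orbit of $M(X)$ under change of basis is open in the variety defined by
(\ref{preproj}).
\end{lemma}
\begin{proof}
Take $X$ minimal. The cohomology of $\Hom(X,X)$ has total dimension $2$, as it
does for $P_v$. The identity is a cycle, and so is $t_{v'}\otimes e$, where $e$
is a homogeneous projection of rank one on some nonzero $V_{v'}$. These are
independent in cohomology. Indeed, a boundary has no term of length $0$, and
the sum of the supertraces of its coefficients of length $2$ is zero. So every
cycle has the same terms of length $1$ as some boundary.

Let $(y'_a)$ be a solution of the linearisation of (\ref{preproj}) at $M(X)$.
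We must show that it is tangent to the orbit, and may assume that it is
homogeneous. The map $\phi=\sum p_a\otimes y_a'$ satisfies $d\phi+\phi d=0$. If
its cochain degree is odd, then it is a cycle. So $y'_a=y_a\psi-\psi y_a$ for
some $\psi\in\bigoplus\End V_v$, as required. If the degree is even, let
$\sigma$ act as $(-1)^i$ in cochain degree $i$. Then $\phi\sigma$ is a cycle,
so $y_a'\sigma=y_a\psi+\psi y_a$ for some $\psi$, and hence
$y'_a=y_a(\psi\sigma)-(\psi\sigma)y_a$.
\end{proof}

\subsection{Verifying U1 and U2 for all Artin groups}
Kashiwara and Saito \cite{KS} identify $B(\infty)$ with the set of irreducible
components of the varieties of nilpotent modules. We say that $M$ is
{\em generic for $b$} if its orbit is dense in the component $b$. In that case
we have the following, where the first two statements are from \cite{KS} and
the third is \cite[Theorem 5.3]{BK}; see also \cite[Section 5]{BKT}.
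\begin{enumerate}
\item[(a)] The largest quotient of $M$ of the form $S_v^k$ has
$k=\varepsilon_v(b)$, and its kernel is generic for $\tilde e_v^{\,k}b$.
\item[(b)] The largest submodule of $M$ of the form $S_v^k$ has
$k=\varepsilon_v^*(b)$, and the quotient is generic for $(\tilde e_v^*)^kb$.
\item[(c)] If $\varepsilon_v(b)=0$, then $\Sigma_vM$ is generic for
$\mathsf S_v(b)$.
\end{enumerate}
For $X$ as in Lemma~\ref{rigid}, the module $M(X)$ is generic for a unique
element $b(X)$ of $B(\infty)$.

\begin{proposition}\label{compare}
For such a complex $X$, we have $b(\Phi_v^{\pm1}X)=\theta_v^{\pm1}(b(X))$.
\end{proposition}
\begin{proof}
Let $b=b(X)$, $b'=b(\Phi_vX)$ and $k=\varepsilon_v(b)$. The module
$\Sigma_vM(X)$ is unchanged if we replace $M(X)$ by the kernel in (a). So by
(a) and (c) it is generic for $\mathsf S_v(\tilde e_v^{\,k}b)$. It has no
submodule $S_v$, so Lemma~\ref{twistlem} and (b) show that
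$\varepsilon_v^*(b')=k$ and
$(\tilde e_v^*)^kb'=\mathsf S_v(\tilde e_v^{\,k}b)$. By
Proposition~\ref{action}, this says that $b'=\theta_v(b)$. Applying this to
$\Phi_v^{-1}X$ gives the formula for the inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{representation}]
Let $\Theta$ be a bipartite graph as in Theorem~\ref{detect}. In the braid
group on $m$ strands, take the product of the odd generators and the product of
the even generators. Both alternating words of length $m$ in these two elements
equal the Garside element \cite{BS}. So by (1) the rule
$x_i\mapsto\prod_{v\in I_i}x_v$ defines a homomorphism $A\to A(\Theta)$. It
sends $x_i^2$ to a product of squares of generators, and hence maps $P$ into
the pure Artin group of $\Theta$. By Proposition~\ref{unipotent}, the resulting
action of $A$ on $U_R$ satisfies U2.

Suppose that a word $g$ in the $x_i^{\pm1}$ acts trivially on $U_R$. Then it
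acts trivially on $U$, and so on $B(\infty)$. Let $v\in I_0$. By
Proposition~\ref{compare} we have $b(gP_v)=b(P_v)$, and so $M(gP_v)=S_v$. Thus
$gP_v$ is equivalent to a shift of $P_v$. None of the twists involved is at
$v$, so the last statement of Lemma~\ref{twistlem} shows that the shift is
zero. By (2), the word $g$ represents the identity, and U1 holds.
\end{proof}

Theorems~\ref{criterion} and~\ref{representation} are now proved, and with them
Theorem~\ref{main}.

\end{document}
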